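# Polynomial-size descriptions of symmetric convex bodies and the optimality of John's $\sqrt d$ bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every symmetric convex body in $\mathbb R^d$ is within a factor $\sqrt d$ of an ellipsoid. For every fixed $\gamma>0$ and large $d$, it is also within a factor $\gamma\sqrt d$ of a polytope with polynomially many vertices. The known lower bounds, for polytopes and for their projections, are of order $\sqrt{d/\log d}$, which is the correct order for polytopes approximating the Euclidean ball. In this work we close the gap. In the worst case, no description of polynomial size achieves a factor $o(\sqrt d)$, whether it uses vertices, facets, linear or semidefinite lifts, or arbitrary quadratic inequalities with auxiliary variables. More generally, for every factor $\tau>1$, the worst-case sizes of all these descriptions are polynomially equivalent to one matrix parameter: the largest order of a matrix of rank at most $d$ with unit diagonal and off-diagonal entries smaller than $1/\tau$ in absolute value. We also give explicit bodies which are harder to approximate than the ball. One of them, the convex hull of a spherical design, shows that for $d$ a power of $4$ even the leading constant in $\sqrt d$ cannot be improved with $o(d^{3/2})$ vertices.

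## 1. INTRODUCTION

Convex bodies in high dimension appear as unit balls of norms, feasible regions and confidence sets. A general body has no finite description, so in computations it is replaced by a simpler set. The classical choice is the ellipsoid of John [15], which takes $O(d^2)$ numbers to specify and approximates a symmetric body in $\mathbb R^d$ within a factor $\sqrt d$. It is natural to ask a) whether some description of polynomial size does better by an unbounded factor, b) how much is gained by allowing auxiliary variables or nonlinear constraints, and c) whether the Euclidean ball is the hardest body to approximate by polytopes. Problems of this kind are the subject of the survey of Barvinok and Veomett [5].

### 1.1. APPROXIMATION BY POLYTOPES AND THEIR PROJECTIONS

Throughout, $d\ge2$, and a *body* is a compact convex set $K=-K\subset\mathbb R^d$ with non-empty interior. For $\tau>1$, a set $P\subset\mathbb R^d$ is a *$\tau$-approximation* of $K$ if
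$$P\subset K\subset \tau P .$$
We write $B$ for the Euclidean unit ball. The letters $c,C$ denote positive absolute constants, whose values may change from line to line.

Barvinok [4] proved that, for $1\le k\le d$, every body has a $C\sqrt{d/k}$-approximation with at most $8\binom{d+k}{k}$ vertices. For the ball, the best factor with $n$ vertices, $2d\le n\le e^d$, has order $\sqrt{d/\log(n/d)}$; see [3], [9], [17].

Answering a question from [5], Litvak, Rudelson and Tomczak-Jaegermann [18] constructed a body whose Banach–Mazur distance from every projection of a section of the $N$-dimensional simplex is at least
$$c\sqrt{\frac{d}{\log\bigl(2N\log(2N)/d\bigr)}} .$$
Thus, for polynomial size, the worst-case factor was known to lie between the orders $\sqrt{d/\log d}$ and $\sqrt d$. To our knowledge this gap has remained open, both for polytopes and for their projections. We show that $\sqrt d$ is the true order.

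The paper is organized as follows. The rest of this section defines the descriptions that we allow, and Section 2 collects three standard tools. In Section 3 we reduce the approximation problem to a question about matrices, with no loss in $\tau$. In Section 4 we derive the $\sqrt d$ threshold, and in Section 5 we examine two explicit bodies. The reduction is proved in the Appendix.

### 1.2. DESCRIPTIONS OF BOUNDED SIZE

For an integer $N\ge d$, we say that $P\subset\mathbb R^d$ has *size at most $N$* if
$$P=\bigl\{x\in\mathbb R^d:\ \exists\, y\in\mathbb R^N \text{ with } q_1(x,y)\ge0,\dots,q_N(x,y)\ge0\bigr\},\tag{1.1}$$
where the $q_i$ are real polynomials of degree at most $2$. The coefficients are unrestricted, and $P$ need not be convex. The usual descriptions are special cases.

1. A polytope with $n$ vertices has size at most $n+2d+2$. The auxiliary variables are the coefficients of a convex combination, and each equation counts as two inequalities.
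2. A projection $\{x:\exists y,\ Ex+Fy\le b\}$ of a polyhedron with $n$ inequalities has size at most $\max(d,n)$. Indeed, linearly dependent columns of $F$ can be discarded.
3. A projection $\{x:\exists y,\ L(x,y)\succeq0\}$, where $L$ is an affine map into the symmetric $n\times n$ matrices, has size at most $\max(d,2n^2)$. At most $n(n+1)/2$ of the variables $y$ are needed, and the constraint can be written as $L(x,y)=ZZ^\top$ with $Z\in\mathbb R^{n\times n}$.

Let $V(d,\tau)$ be the least $n$ such that every body in $\mathbb R^d$ has a $\tau$-approximation which is a polytope with at most $n$ vertices. Let $S(d,\tau)$ be the least $N\ge d$ such that every body has a $\tau$-approximation of size at most $N$. Then
$$V(d,\tau)\ge d+1,\qquad S(d,\tau)\le V(d,\tau)+2d+2 .\tag{1.2}$$

**Remark 1.1.** Lower bounds for $S$ also apply to the Banach–Mazur distance, which allows a linear map and a choice of centre. Invertible affine maps preserve size. If $P-z\subset K-z\subset\tau(P-z)$, then $(P-P)/2$ is a $\tau$-approximation of $K=(K-K)/2$, and its size is at most three times that of $P$.

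## 2. NETS AND SIGN PATTERNS

We recall three results from discrete and real algebraic geometry.

**Proposition 2.1** ($\varepsilon$-net theorem for half-spaces; [14], [19, Ch. 10]). *Let $\pi$ be a probability measure on a finite set $X\subset\mathbb R^d$, and let $0<\varepsilon\le1/2$. There is a subset of $X$ with at most $Cd\,\varepsilon^{-1}\log(1/\varepsilon)$ points which meets every closed half-space of $\pi$-measure at least $\varepsilon$.*

**Proposition 2.2** (elimination of one block of quantifiers; [23]). *Let $g_1,\dots,g_s$ be real polynomials of degree at most $D$ in $(z,y)\in\mathbb R^m\times\mathbb R^\ell$, where $D\ge2$ and $m,\ell\ge1$. The condition*
$$\exists y:\quad g_1(z,y)\ge0,\ \dots,\ g_s(z,y)\ge0$$
*is equivalent to a Boolean combination of sign conditions on at most $(sD)^{C\ell m}$ polynomials in $z$, each of degree at most $(sD)^{C\ell}$.*

**Proposition 2.3** (number of sign patterns; [22], [19, §6.2]). *The signs of $T\ge1$ real polynomials of degree at most $D\ge1$ on $\mathbb R^m$ form at most $(CDT)^m$ distinct vectors in $\{-1,0,1\}^T$.*

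## 3. WORST-CASE SIZE AND PERTURBED IDENTITY MATRICES

Let $A(d,\tau)$ be the largest $M$ for which there is a real $M\times M$ matrix $(a_{ij})$ of rank at most $d$ with
$$a_{ii}=1,\qquad |a_{ij}|<1/\tau\quad (i\ne j).\tag{3.1}$$
The matrix is not required to be symmetric. The identity matrix gives $A(d,\tau)\ge d$.

The number $A(d,\tau)$ is finite. In the maximum norm, the rows of the matrix are unit vectors in a space of dimension at most $d$, at mutual distance greater than $1-1/\tau$. Comparing volumes gives $M\le\bigl(1+2\tau/(\tau-1)\bigr)^d$.

### 3.1. The Bodies Associated with a Matrix

Consider an $M\times M$ matrix of rank at most $d$, with unit diagonal and with off-diagonal entries of absolute value at most $\mu$, where $\mu>0$. Factor it as $a_{ij}=\langle u_i,w_j\rangle$ with $u_i,w_j\in\mathbb R^d$. Fix $\delta>0$ such that $\delta|w_j|\le\mu$ for every $j$. For $I\subset[M]=\{1,\dots,M\}$, define the body
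$$K_I=\operatorname{conv}\bigl(\delta B\cup\{\pm u_i:i\in I\}\bigr).\tag{3.2}$$
Every $x\in K_I$ can be written as
$$x=\lambda_0b+\sum_{i=1}^M\lambda_iu_i,\qquad |b|\le\delta,\qquad \sum_{i=0}^M|\lambda_i|\le1,$$
with $\lambda_i=0$ for $i\in[M]\setminus I$. In such a representation,
$$|\langle x,w_j\rangle|\le|\lambda_j|+\mu\qquad (j\in[M]).\tag{3.3}$$

We first look at vertices, for which the single body $K_{[M]}$ gives a lower bound.

**Proposition 3.1.** *A polytope which is a $\tau$-approximation of $K_{[M]}$ has at least $M(1/\tau-\mu)$ vertices.*

*Proof.* Let $P$ be such a polytope, with $n$ vertices. Fix a representation $(\lambda_i(v))$ of each vertex $v$. Since $u_j/\tau\in P$, some vertex satisfies $\langle v,w_j\rangle\ge1/\tau$. By (3.3), this vertex has $|\lambda_j(v)|\ge1/\tau-\mu$. Summing over $j$ gives
$$M(1/\tau-\mu)\le\sum_v\sum_{j=1}^M|\lambda_j(v)|\le n .\qquad\square$$

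### 3.2. General Case

**Theorem 3.2.** *Let $d\ge2$, $\tau>1$ and $A=A(d,\tau)$.*

1. *Every body in $\mathbb R^d$ has a $\tau$-approximation which is a symmetric polytope with at most $C\,dA\log A$ vertices.*
2. *There is a body in $\mathbb R^d$ which has no $\tau$-approximation of size less than $cA^{1/8}$.*

*Consequently, up to absolute constant factors,*
$$\log V(d,\tau)\asymp\log S(d,\tau)\asymp\log A(d,\tau).\tag{3.4}$$

**Remark 3.3.** The same $\tau$ appears in all three terms of (3.4). A lift can be exponentially smaller than the vertex description of a particular body, but in the worst case the saving is at most polynomial, at every level of accuracy. By polarity, part 1 also holds with facets in place of vertices.

The proof uses two known schemes. In part 1, linear programming duality is followed by a net, as in Alon and Kleitman [2]; $\varepsilon$-nets were applied to polytope approximation by Naszódi [21]. Part 2 compares the number of bodies with the number of descriptions, as in [18] and in the lower bounds for extended formulations of Rothvoß [24] and of Briët, Dadush and Pokutta [7]. We count descriptions by the sign-pattern method of Goldberg and Jerrum [13].

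## 4. HIGH-DIMENSIONAL ASYMPTOTICS

### 4.1. The order of perturbed identity matrices

**Lemma 4.1.** *Let $\tau>1$.*

1. *If $p$ is a prime with $p^2\le d$, then $A(d,\tau)\ge p^{\lceil p/\tau\rceil}$.*
2. *$A(d,\tau)\ge\lfloor \exp(d/(4\tau^2))\rfloor$.*
3. *If $k$ is an integer with $1\le k\le d$ and $\tau\ge2\sqrt{ed/k}$, then $A(d,\tau)\le2\binom{d+k-1}{k}$.*

*Proof.* For part 1, put $k=\lceil p/\tau\rceil-1$, so that $0\le k<p/\tau$. To each polynomial $f\in\mathbb F_p[t]$ of degree at most $k$, assign the unit vector
$$u_f=p^{-1/2}\sum_{t\in\mathbb F_p}e_{(t,f(t))}\ \in\ \mathbb R^{\mathbb F_p\times\mathbb F_p}\subset\mathbb R^d .\tag{4.1}$$
Distinct polynomials agree at no more than $k$ points. Hence $0\le\langle u_f,u_g\rangle\le k/p<1/\tau$ for $f\neq g$, and the Gram matrix of these $p^{k+1}$ vectors satisfies (3.1).

For part 2, take $M=\lfloor \exp(d/(4\tau^2))\rfloor$ independent uniform vectors in $\{\pm d^{-1/2}\}^d$. By Hoeffding's inequality, the probability that some pair has inner product at least $1/\tau$ in absolute value is at most $M(M-1)\exp(-d/(2\tau^2))<1$.

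For part 3, let $(a_{ij})$ be an $M\times M$ matrix of rank at most $d$ satisfying (3.1), and factor it as in Section 3.1. The matrix $H$ with entries
$$a_{ij}^k=\langle u_i^{\otimes k},w_j^{\otimes k}\rangle$$
has rank at most $r=\binom{d+k-1}{k}$, the dimension of the space of symmetric tensors of order $k$. The Cauchy–Schwarz inequality for its singular values gives
$$M^2=(\operatorname{Tr}H)^2\le r\sum_{i,j}H_{ij}^2\le r\bigl(M+M^2\tau^{-2k}\bigr).$$
Since $r\le(2ed/k)^k\le\tau^{2k}/2$, it follows that $M\le2r$. $\square$

**Remark 4.2.** These estimates are known. The vectors (4.1) go back to Kautz and Singleton [16] and were used in compressed sensing by DeVore [11]. Part 3 is the argument of Alon [1]. Together with Theorem 3.2, it recovers the bound from [4] quoted in Section 1.1, up to a polynomial in the number of vertices.

### 4.2. The $\sqrt d$ threshold

For $N\ge d$, let
$$\tau^*(d,N)=\inf\{\tau>1:\ S(d,\tau)\le N\}$$
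be the best factor that descriptions of size at most $N$ guarantee for all bodies.

**Theorem 4.3.** *For $d\ge4$ and $1\le a\le d$,*
$$c\,\frac{\sqrt d}{a}\ \le\ \tau^*(d,d^a)\ \le\ C\sqrt{\frac da}\,.\tag{4.2}$$
*Moreover, for a sequence of factors $\tau_d>1$, the following are equivalent:*

1. *$V(d,\tau_d)$ is bounded by a polynomial in $d$;*
2. *$S(d,\tau_d)$ is bounded by a polynomial in $d$;*
3. *$\inf_d\tau_d/\sqrt d>0$.*

*Proof.* Suppose that $S(d,\tau)\le d^a$. By (3.4), $\log A(d,\tau)\le Ca\log d$. Bertrand's postulate gives a prime $p$ with $\sqrt d/2\le p\le\sqrt d$. Since $p\ge2$, we also have $p\ge d^{1/4}$. Part 1 of Lemma 4.1 then gives
$$\log A(d,\tau)\ge\frac p\tau\log p\ge\frac{\sqrt d\,\log d}{8\tau}.\tag{4.3}$$
Hence $\tau\ge c\sqrt d/a$, which is the lower bound in (4.2).

By part 3 of Lemma 4.1, $A(d,2\sqrt{ed/k})\le2d^k$ for $1\le k\le d$. By (3.4), there is an absolute constant $C_0\ge1$ such that
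$$\max\bigl\{V(d,2\sqrt{ed/k}),\ S(d,2\sqrt{ed/k})\bigr\}\le d^{C_0k}.\tag{4.4}$$
If $a\ge C_0$, the upper bound in (4.2) follows by taking $k=\lfloor a/C_0\rfloor$. If $a<C_0$, it follows from John's theorem, since an ellipsoid has size at most $d$.

For the equivalence, (1.2) shows that 1 implies 2, and the lower bound just proved shows that 2 implies 3. If $\tau_d\ge\gamma\sqrt d$, apply (4.4) with a fixed $k\ge4e/\gamma^2$, for all $d\ge k$. This shows that 3 implies 1. $\square$

**Remark 4.4.** For fixed $a>1$, the lower bound in (4.2) improves that of [18] by a factor of order $\sqrt{\log d}$. It also holds for a much larger class of approximating sets. By Section 1.2, one body is hard for vertices, facets, linear lifts and semidefinite lifts at the same time. In terms of norms, the worst-case distortion of a linear embedding of a $d$-dimensional normed space into $\ell_\infty^{\lfloor d^a\rfloor}$ is at least $c\sqrt d/a$.

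**Corollary 4.5.** *For $4\le\tau\le\sqrt d$, both $\log V(d,\tau)$ and $\log S(d,\tau)$ lie between*
$$c\,\max\Bigl\{\frac d{\tau^2},\ \frac{\sqrt d\,\log d}{\tau}\Bigr\}\qquad\text{and}\qquad C\,\frac{d\log\tau}{\tau^2}.$$

*Proof.* By (3.4), it suffices to estimate $\log A(d,\tau)$. The lower bound follows from (4.3), part 2 of Lemma 4.1 and the inequality $A(d,\tau)\ge2$.

For the upper bound, take $k=\lceil4ed/\tau^2\rceil$. Then $k\le12d/\tau^2\le d$, and part 3 of Lemma 4.1 gives $A(d,\tau)\le2(2ed/k)^k\le\tau^{2k}$. $\square$

## 5. ILLUSTRATION WITH EXPLICIT BODIES

The body in part 2 of Theorem 3.2 is obtained by counting. For approximation with few vertices, Proposition 3.1 gives explicit examples.

### 5.1. Graphs of polynomials

Let $d=p^2$ with $p$ prime, and let $1\le k<p/2$. Consider the body
$$K=\operatorname{conv}\bigl((k/p)B\cup\{\pm u_f:\deg f\le k\}\bigr),$$
with $u_f$ as in (4.1). Apply Proposition 3.1 to the Gram matrix of these vectors, with $\mu=\delta=k/p$ and $\tau=\sqrt d/(2k)$. Every polytope which is a $\tau$-approximation of $K$ has at least
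$$p^{k+1}\Bigl(\frac{2k}p-\frac kp\Bigr)=k\,d^{k/2}$$
vertices.

For the same factor, the ball needs at most $e^{Ck^2}d$ vertices. For fixed $k$ this is linear in $d$, so the ball is far from being the hardest symmetric body.

### 5.2. A spherical design and the leading constant

When $d$ is a power of $4$, Kerdock sets give $d/2+1$ orthonormal bases of $\mathbb R^d$ such that vectors from different bases have inner product $\pm d^{-1/2}$ [8], [10]. These vectors and their negatives form a spherical $5$-design. Let $K$ be their convex hull. It contains a cross-polytope with unit vertices, and hence the ball $d^{-1/2}B$.

**Corollary 5.1.** *Let $d$ be a power of $4$ and let $0<\eta<1$. A polytope which is a $\sqrt d/(1+\eta)$-approximation of $K$ has at least $\eta\,d^{3/2}/2$ vertices.*

*Proof.* Apply Proposition 3.1 to the Gram matrix of the basis vectors, with $M=d(d+2)/2$ and $\mu=\delta=d^{-1/2}$. $\square$

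**Remark 5.2.** Every body has a $(1+\eta)\sqrt d$-approximation with $Cd/\eta^2$ vertices. This follows by applying the sparsification theorem of Batson, Spielman and Srivastava [6] to John's decomposition of the identity, as in Gluskin and Litvak [12]. Therefore, along powers of $4$, the worst-case factor with $n$ vertices is $(1+o(1))\sqrt d$ whenever $n/d\to\infty$ and $n/d^{3/2}\to0$.

## 6. CONCLUSION

We have shown that the worst-case cost of approximating a symmetric convex body within a factor $\tau$ is polynomially equivalent to $A(d,\tau)$, for each kind of description in Section 1.2. Descriptions of polynomial size can therefore improve John's factor by any fixed constant, but not by a factor tending to infinity. The lower bound $\sqrt{d/\log d}$ corresponds to random configurations of vectors. The extra $\sqrt{\log d}$ comes from algebraic configurations, whose inner products are smaller.

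We have not determined the dependence on $a$ in (4.2). Nor have we decided whether the factor $\log\tau$ in Corollary 4.5 is needed when $\tau$ is a large constant. By Theorem 3.2, both questions reduce to the corresponding gap in the rank problem for perturbed identity matrices [1].

## 7. APPENDIX

### 7.1. Proof of Theorem 3.2, part 1

Let $h_K(y)=\max_{x\in K}\langle x,y\rangle$ be the support function of the body $K$, and let $\Sigma=\{y:h_K(y)=1\}$. For each $y\in\Sigma$, choose $x(y)\in K$ with $\langle x(y),y\rangle=1$.

Fix a finite non-empty set $Y\subset\Sigma$. For $y,y'\in Y$, write $y\sim y'$ when
$$\max\bigl\{|\langle x(y),y'\rangle|,\ |\langle x(y'),y\rangle|\bigr\}\ge1/\tau .$$
This relation is reflexive and symmetric. If no two of the distinct points $y_1,\dots,y_M$ are related, then the matrix $(\langle x(y_i),y_j\rangle)$ has rank at most $d$ and satisfies (3.1). Hence $M\le A$.

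We claim that every probability measure $\nu$ on $Y$ satisfies
$$Q(\nu):=\sum_{y\sim y'}\nu(y)\nu(y')\ge1/A,\tag{7.1}$$
where the sum is over ordered pairs. We use the argument of Motzkin and Straus [20]. Take a minimizer of $Q$ with the smallest possible support, and suppose that the support contains distinct related points $y,y'$. Moving mass $s$ from $y$ to $y'$ changes $Q$ by a linear function of $s$, since the coefficient of $s^2$ is $1+1-2=0$. We can therefore remove one of the two points from the support without increasing $Q$, which is a contradiction. So the support has at most $A$ points, no two of them related, and the minimum equals $\sum_y\nu(y)^2\ge1/A$.

By (7.1) and the definition of the relation,
$$\sum_{y\in Y}\nu(y)\,\nu\{y':|\langle x(y),y'\rangle|\ge1/\tau\}\ge\frac1{2A}.$$
Put $X=\{\pm x(y):y\in Y\}$, which is a subset of $K$. It follows that for every $\nu$ there is $x\in X$ with
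$$\nu\{y':\langle x,y'\rangle\ge1/\tau\}\ge\frac1{4A}.$$
The minimax theorem for finite games now gives a probability measure $\pi$ on $X$ such that
$$\pi\{x:\langle x,y'\rangle\ge1/\tau\}\ge\frac1{4A}\qquad\text{for every }y'\in Y .$$
By Proposition 2.1, there are points $x_1,\dots,x_n\in K$, with repetitions allowed, such that $\max_i\langle x_i,y'\rangle\ge1/\tau$ for every $y'\in Y$. Here $n=\lceil CdA\log A\rceil$ does not depend on $Y$.

For $y\in\Sigma$, the set
$$F_y=\bigl\{(x_1,\dots,x_n)\in K^n:\ \max_i\langle x_i,y\rangle\ge1/\tau\bigr\}$$
is compact. We have shown that any finitely many of these sets intersect, so all of them have a common point $(x_1,\dots,x_n)$. The polytope $P=\operatorname{conv}\{\pm x_1,\dots,\pm x_n\}$ lies in $K$ and satisfies $h_P\ge h_K/\tau$. Thus $K\subset\tau P$, and $P$ has at most $2n$ vertices. $\square$

### 7.2. Proof of Theorem 3.2, part 2 and (3.4)

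Take an $A\times A$ matrix of rank at most $d$ satisfying (3.1). Choose $\mu\in(0,1/\tau)$ which bounds its off-diagonal entries in absolute value. Form the bodies $K_I$, $I\subset[A]$, as in (3.2), and define the test points $z_j=u_j/\tau$.

Any $\tau$-approximation $P$ of $K_I$ satisfies
$$\{j\in[A]:z_j\in P\}=I .\tag{7.2}$$
Indeed, if $j\in I$, then $u_j\in K_I\subset\tau P$, so $z_j\in P$. If $j\notin I$, then (3.3) gives
$$\langle x,w_j\rangle\le\mu<1/\tau=\langle z_j,w_j\rangle\qquad\text{for all }x\in K_I .$$
In this case $z_j\notin K_I$, and so $z_j\notin P$.

Let $N=S(d,\tau)$, which is finite by part 1. By (7.2), sets of size at most $N$ cut out all $2^A$ subsets of the test points. We now bound the number of subsets that they can cut out.

A description (1.1) is specified by its vector of coefficients $\theta\in\mathbb R^m$, where
$$m=N\binom{d+N+2}{2}\le N(N+1)(2N+1)\le4N^3,$$
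because $N\ge d\ge2$. Write $P_\theta$ for the corresponding set. The condition $x\in P_\theta$ is an existential formula with $N$ quantified variables and at most $5N^3$ free variables $(\theta,x)$. It involves $N$ polynomials of degree at most $3$ in $(\theta,x,y)$. By Proposition 2.2, it is determined by the signs of $T$ polynomials in $(\theta,x)$ of degree at most $D$, where
$$\log T+\log D\le CN^4\log(3N).$$

Substituting $x=z_1,\dots,z_A$ gives at most $AT$ polynomials in $\theta$. Their signs determine the set $\{j:z_j\in P_\theta\}$. By Proposition 2.3,
$$2^A\le(CDAT)^{4N^3}.$$
Taking logarithms and using $\log A\le\sqrt A$, we obtain
$$A\le CN^3\sqrt A+CN^7\log(3N).$$
Hence $A\le CN^8$, that is, $S(d,\tau)\ge cA^{1/8}$. This proves part 2.

Finally, since $S(d,\tau)\ge2$, part 2 gives $\log A\le C\log S(d,\tau)$. By (1.2), $\log S(d,\tau)\le C\log V(d,\tau)$. Since $A\ge d\ge2$, part 1 gives $\log V(d,\tau)\le C\log A$. These three inequalities prove (3.4). $\square$
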